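\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{times}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{example}{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\Lam}{\Lambda}
\newcommand{\V}{\mathbf{V}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\zz}{\mathsf{z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\underline{\Hom}}
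\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\bil}[1]{\langle #1\rangle}

\begin{document}

\title{Semicanonical bases, singular supports and open orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be an irreducible component of one of Lusztig's nilpotent varieties
of Dynkin type, and let $nZ$ be the component whose Lusztig datum is $n$
times that of $Z$. We prove that if $Z$ has no open orbit, then for all
large $n$ the dual semicanonical basis vector of $nZ$ does not belong to
the dual canonical basis. Moreover $nZ$ occurs, with a multiplicity tending
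to infinity, in the characteristic cycle of the intersection complex of
another orbit. Thus every component without an open orbit gives rise to
singularities of the kind discovered by Kashiwara and Saito. We deduce that
the two bases agree on the multiples of $Z$ if and only if $Z$ has an open
orbit. The proof rests on a result valid for all finite-dimensional
algebras: an integral weight is non-rigid if and only if it admits a moduli
space of stable modules of positive dimension.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{}
Let $Q$ be a quiver of Dynkin type $\A$, $\D$ or $\E$, let $\n$ be the
positive part of the corresponding simple Lie algebra, and let $N$ be the
unipotent group with Lie algebra $\n$. The algebra $U(\n)$ has two
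distinguished bases, the canonical basis $\B$ \cite{Lu90} and the
semicanonical basis $\cS$ \cite{Lu00}. We denote by $\B^*$ and $\cS^*$ the
dual bases of $\C[N]$.

Let $M_1,\ldots,M_r$ be the indecomposable representations of $Q$. For
$\mm\in\N^r$ the representation $M(\mm)=\bigoplus_i M_i^{m_i}$ determines an
orbit $\orb_\mm$ in a representation space $\rep(Q,\V)$. Let $L_\mm$ be the
intersection complex of its closure, and let $Z_\mm$ be the closure of its
conormal bundle. The $Z_\mm$ are the irreducible components of the varieties
$\Lam_\V$ of modules over the preprojective algebra $\Lam$ of $Q$. The
sheaf $L_\mm$ defines $b_\mm\in\B$ and $b^*_\mm\in\B^*$, and the component
$Z_\mm$ defines $\rho_\mm\in\cS^*$. We are interested in the coefficients of
the two expansions
\[
\rho_\mm=\sum_{\mm'}c_{\mm,\mm'}\,b^*_{\mm'},
\qquad
CC(L_{\mm'})=\sum_{\mm}\mu_{\mm,\mm'}\,[Z_\mm].
\]
Here $CC$ is the characteristic cycle, so that $\mu_{\mm,\mm'}>0$ if and
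only if $Z_\mm$ is contained in the singular support $SS(L_{\mm'})$.

\subsection{}
Lusztig \cite{Lu91} expected $(\mu_{\mm,\mm'})$ to be the identity matrix.
Kashiwara and Saito \cite{KSa} found a nonzero entry off the diagonal in
type $\A_5$. Gei\ss, Leclerc and Schr\"oer \cite{GLS1} proved that
$(c_{\mm,\mm'})$ is the identity matrix only in types $\A_k$ with $k\le4$.
They also observed that in type $\A_5$ the two matrices fail to be diagonal
at the same place. In their example one starts with a component $Z_\mm$
without an open orbit, the one which labels Leclerc's imaginary vector
\cite{Le}. One still has $\rho_\mm=b^*_\mm$, and both anomalies appear at
$2\mm$. Related examples were studied in \cite{Ba,BKK,CFK,W}, and the
relation between the two matrices in \cite{DX}.

This leaves the problem of locating the anomalies in general. The open orbit
conjecture \cite[\S18]{GLS4} predicts that $\rho_\mm=b^*_\mm$ whenever
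$Z_\mm$ has an open orbit. For cluster monomials this follows from
\cite{KKKO,Q1}. The example above shows that the naive converse is false.
Moreover the method of \cite{GLS1} for telling the two bases apart uses the
identity $\rho_{2\mm}=\rho_\mm^2$. So it needs two generic points of $Z_\mm$
to have no extensions, which is a strong restriction when $\Lam$ is wild.

\subsection{}
We show that the problem has a uniform answer if one considers all the
multiples of $\mm$ together.

\begin{Thm}\label{ThmA}
For $\mm\in\N^r$ the following are equivalent:
\begin{itemize}
\item[(a)] $Z_\mm$ contains an open orbit;
\item[(b)] $\rho_{n\mm}=b^*_{n\mm}$ for all $n\ge1$;
\item[(c)] $\rho_{n\mm}\in\B^*$ for infinitely many $n$;
\item[(d)] for all $n\ge1$, the only $\mm'$ with
$Z_{n\mm}\subseteq SS(L_{\mm'})$ is $\mm'=n\mm$;
\item[(e)] the property in {\rm(d)} holds for infinitely many $n$.
\end{itemize}
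\end{Thm}

The implications from (a) to the other conditions contain the Dynkin case of
the open orbit conjecture. We include a short proof of them in order to have
the full equivalence. The main point of this paper is the opposite
direction, which we prove in the following quantitative form.

\begin{Thm}\label{ThmB}
Assume that $Z_\mm$ has no open orbit. Then there exist a nonzero vector
$\uu\in\Z^r$, an integer $e\ge1$ and a rational number $C>0$ such that, for
all large $n$, we have $n\mm+\uu\in\N^r$ and
\[
c_{n\mm,\,n\mm+\uu}=(-1)^{e-1}C\,n^e+O(n^{e-1}),
\qquad
\mu_{n\mm,\,n\mm+\uu}\ \ge\ |c_{n\mm,\,n\mm+\uu}|.
\]
\end{Thm}

So the example of Kashiwara and Saito is an instance of a general rule. Every
component without an open orbit produces infinitely many reducible singular
supports, with unbounded multiplicities, and the bases $\B$ and $\cS$ differ
at the same places.

\subsection{}
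The integer $e$ is the dimension of a moduli space of modules over a certain
finite-dimensional algebra, and $C$ is $\frac{1}{e!}\binom{2e-2}{e-1}$ times
its degree. The existence of this moduli space follows from the next result.
The terminology is recalled in Section~\ref{inj}.

\begin{Thm}\label{ThmC}
Let $A$ be a finite-dimensional $\C$-algebra. An integral weight $\theta$ is
rigid if and only if, for every dimension vector $\gamma$, there are only
finitely many isomorphism classes of $\theta$-stable $A$-modules of dimension
vector $\gamma$.
\end{Thm}

The ``only if'' part is well known. For the relation of the ``if'' part to
the $\tau$-tilted Brauer--Thrall conjectures, and for results under a
tameness assumption, see \cite{Pf}.

Theorem~\ref{ThmB} is then obtained by comparing a single coefficient in the
cluster expansions of $\rho_{n\mm}$ and $b^*_{n\mm}$. For $\rho_{n\mm}$ this
coefficient is the Euler characteristic of a quiver Grassmannian lying over a
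determinantal hypersurface of degree $n$ in the moduli space, and it grows
like $n^e$. For $b^*_{n\mm}$ it is the value at $1$ of a symmetric Laurent
polynomial with nonnegative coefficients, and this forces it to stay bounded.
That the difference between generic and canonical bases can be seen in the
cohomology of quiver Grassmannians of generic modules goes back to Nakajima's
work on bipartite quivers \cite{N}. We use the description of $\cS^*$ by
generic morphisms, due to \cite{GLS5} and \cite{Pl}, and the cluster
expansions of $\B^*$ obtained in \cite{KK,Q1,Q2}.

\subsection{}
Sections~\ref{inj}--\ref{grass} deal with an arbitrary finite-dimensional
algebra. After some preliminaries, we prove the ``if'' part of
Theorem~\ref{ThmC} in Section~\ref{fam}, and we estimate the Euler
characteristics in Section~\ref{grass}. In Section~\ref{van} we compare the
matrices $(c_{\mm,\mm'})$ and $(\mu_{\mm,\mm'})$. Section~\ref{clus} collects
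what we need from the theory of cluster algebras, and Section~\ref{bound}
contains the estimate for $\B^*$. Theorems~\ref{ThmB} and~\ref{ThmA} are
proved in Sections~\ref{proofB} and~\ref{proofA}.

\subsection{}
We work over $\C$, and all modules are finite-dimensional. We write $\hom$
for $\dim\Hom$, $D$ for the duality of vector spaces, and $\Gr_\gamma(K)$ for
the variety of submodules of $K$ with dimension vector $\gamma$. Dimension
vectors are ordered componentwise, and $|\gamma|=\sum_i\gamma_i$. Integrals
of constructible functions are taken with respect to the Euler characteristic
$\chi$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Morphisms between injective modules}\label{inj}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{}\label{rigid}
Let $A$ be a finite-dimensional algebra, which we may assume to be basic,
with $s$ simple modules. A {\it weight} is a linear form
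$\theta:\Z^s\to\Z$. We write $\theta(J)$ for its value on the dimension
vector of a module $J$. The weight of a morphism $d:I'\to I''$ between
injective modules is defined by
\[
\theta(J)=\hom(J,I')-\hom(J,I'').
\]
Set
\[
\mathsf E(d)=\Hom(I',I'')\big/\big(\End(I'')\,d+d\,\End(I')\big).
\]
We call $d$ {\it rigid} if $\mathsf E(d)=0$, that is, if its orbit under the
automorphisms of $I'$ and $I''$ is open. A weight is {\it rigid} if it is the
weight of some rigid morphism.

A generic morphism $I'\to I''$ is the direct sum of an isomorphism and of a
generic morphism between injective modules without common summand
\cite{DF}. Isomorphisms do not contribute to $\mathsf E$. Hence if the weight
of the pair $(I',I'')$ is rigid, then a generic morphism $I'\to I''$ is rigid.

\begin{Lem}\label{kernel}
Let $K$ be the kernel of $d$. Then $d$ is rigid if and only if $\Hom(K,d)$ is
surjective. In this case $\theta(J)>0$ for every nonzero submodule $J$ of
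$K$.
\end{Lem}

\begin{proof}
The restriction map $\Hom(I',I'')\to\Hom(K,I'')$ is onto, with kernel
$\End(I'')\,d$, and it sends $d\,\End(I')$ onto the image of $\Hom(K,d)$. So
$\mathsf E(d)$ is the cokernel of $\Hom(K,d)$. If this map is onto and
$J\subseteq K$, then $\Hom(J,d)$ is onto as well, because $I''$ is injective.
Thus $\theta(J)=\hom(J,K)$.
\end{proof}

\subsection{}\label{king}
Following King \cite{Ki}, a module $J$ is {\it $\theta$-semistable} if
$\theta(J)=0$ and $\theta(J')\ge0$ for all submodules $J'$. These modules
form an abelian category $\mathcal W$, whose simple objects are the
{\it $\theta$-stable} modules. The semistable modules with a given dimension
vector have a projective moduli space, whose points correspond to the direct
sums of stable modules. If the dimension vector is indivisible and all
semistable modules are stable, this space carries a universal family.

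Since semi-invariants of quivers are spanned by determinants \cite{SV},
King's criterion can be stated as follows, see also \cite{AI,F}.

\begin{Prop}\label{det}
If $J$ is $\theta$-semistable, then for some $n\ge1$ there is a morphism $d$
of weight $n\theta$ between injective modules such that $\Hom(J,d)$ is
invertible.
\end{Prop}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Families of stable modules}\label{fam}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we assume that there are only finitely many $\theta$-stable
modules of each dimension vector, and we prove that $\theta$ is rigid.

\subsection{}
Let $\mathcal T$ be the class of modules all of whose quotients satisfy
$\theta\le0$. Let $\mathcal F$ be the class of modules all of whose nonzero
submodules satisfy $\theta>0$. Then $(\mathcal T,\mathcal F)$ is a torsion
pair \cite[\S3.1]{BKT}. We denote by $tJ$ the torsion submodule of $J$. Let
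\[
\cH=\{Y\in D^b(\md A)\mid H^{-1}(Y)\in\mathcal F,\ H^0(Y)\in\mathcal T,\
H^i(Y)=0\text{ otherwise}\}
\]
be the tilted heart \cite{HRS}. The function
\[
\rk(Y)=\theta(H^{-1}(Y))-\theta(H^0(Y))
\]
is additive on $\cH$ and takes values in $\N$. It vanishes exactly on
$\mathcal W$. Thus $\mathcal W$ is a Serre subcategory of $\cH$, and every
object of the quotient $\overline\cH=\cH/\mathcal W$ has finite length. One
may think of $\cH$ as a category of sheaves on a curve, and of $\overline\cH$
as the generic point of this curve.

\begin{Lem}\label{schur}
Every simple object of $\overline\cH$ has endomorphism ring $\C$.
\end{Lem}

\begin{proof}
Suppose that $S\in\cH$ is simple in $\overline\cH$ and has a non-scalar
endomorphism there. This endomorphism is represented by a morphism
$b:S'\to S''$ of $\cH$, where $S'\subseteq S$ and $S''=S/S_0$, with $S/S'$
and $S_0$ in $\mathcal W$. Let $a:S'\to S''$ be the natural morphism, which
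represents the identity. By Schur's lemma $\alpha a+\beta b$ is invertible in
$\overline\cH$ for all $(\alpha,\beta)\in\C^2\setminus\{0\}$. So its kernel
and cokernel in $\cH$ are semistable modules. These are the cohomology
modules of its cone, hence their dimensions are bounded independently of
$(\alpha,\beta)$. By our assumption only finitely many stable modules occur
among their composition factors in $\mathcal W$.

Apply Proposition~\ref{det} to the direct sum of these stable modules, and
regard the resulting morphism $d$ as a complex in degrees $0$ and $1$. The
functor $\RHom(-,d)$ kills the cone of each $\alpha a+\beta b$. We obtain a
pencil of linear maps
\[
\alpha a^*+\beta b^*:\ H^\bullet\RHom(S'',d)\longrightarrow H^\bullet\RHom(S',d)
\]
between finite-dimensional spaces, invertible for all
$(\alpha,\beta)\neq0$. Its determinant is a binary form without zeros, so
both spaces are zero. But their Euler characteristic is $-n\rk(S)\neq0$, a
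contradiction.
\end{proof}

\begin{Lem}\label{KC}
There exist $A$-modules $K$ and $K'$ such that, for every module $J$,
\[
\hom(J,K)=\theta(J/tJ),\qquad \hom(K',J)=-\theta(tJ).
\]
\end{Lem}

\begin{proof}
By Lemma~\ref{schur} the length category $\overline\cH$ has
finite-dimensional morphism spaces. It is therefore equivalent to the
category of finite-dimensional comodules over a coalgebra \cite{T}. Let $E_S$
be the injective hull of a simple object $S$ in the category of all
comodules. Then
\[
\omega=\Hom\Big(-,\ \bigoplus_S E_S^{\,\rk(S)}\Big)
\]
defines an exact contravariant $\C$-linear functor on $\cH$, and
$\dim\omega(Y)=\rk(Y)$.

The cohomology objects of a module $J$ with respect to $\cH$ are $tJ$ in
degree $0$ and $(J/tJ)[1]$ in degree $1$. By the long exact cohomology
sequence, the contravariant functor $J\mapsto\omega((J/tJ)[1])$ and the
covariant functor $J\mapsto D\omega(tJ)$ are left exact on $\md A$. Hence
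they are of the form $\Hom(-,K)$ and $\Hom(K',-)$.
\end{proof}

\subsection{}
{\it Proof of the ``if'' part of Theorem~\ref{ThmC}.}\quad
Let $K$ and $K'$ be as in Lemma~\ref{KC}. Taking $J=tK$ in the first formula
gives $\Hom(tK,K)=0$, so $tK=0$. The second formula then gives
$\Hom(K',K)=0$.

Let $d_0:I_0\to I_1$ be a minimal injective copresentation of $K$. The
cokernel of $\Hom(J,d_0)$ is $D\Hom(\tau^{-1}K,J)$, where $\tau$ is the
Auslander--Reiten translation. Hence $\hom(J,K)-\hom(\tau^{-1}K,J)$ depends
linearly on the dimension vector of $J$. The same is true of
\[
\hom(J,K)-\hom(K',J)=\theta(J).
\]
So there are projective modules $P$ and $P'$ without common summand such that
\[
\hom(K'\oplus P',J)=\hom(\tau^{-1}K\oplus P,J)
\]
for all $J$. By a theorem of Auslander \cite{Au} we get
$K'\oplus P'\cong\tau^{-1}K\oplus P$. As $\tau^{-1}K$ has no projective
summand, $P'=0$.

Let $I$ be the injective module with $\Hom(-,I)\cong D\Hom(P,-)$, and set
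\[
d=(d_0,0):I_0\longrightarrow I_1\oplus I .
\]
The kernel of $d$ is $K$, and the cokernel of $\Hom(J,d)$ has dimension
$\hom(K',J)$. Thus $d$ has weight $\theta$, and $\Hom(K,d)$ is surjective. By
Lemma~\ref{kernel}, $d$ is rigid. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Grassmannians of generic kernels}\label{grass}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{}
Fix a pair $(I',I'')$ of injective $A$-modules, of weight $\theta$. Let $K_n$
be the kernel of a generic element $d$ of
\[
E_n=\Hom\big((I')^n,(I'')^n\big),
\]
and set $\chi_\delta(n)=\chi(\Gr_\delta(K_n))$ for $\delta\in\N^s$.

\begin{Lem}\label{count}
\begin{itemize}
\item[(a)] If $\theta(\delta)<0$, then $\Gr_\delta(K_n)$ is empty for all
large $n$.
\item[(b)] A fixed nonzero module $J$ with $\theta(J)=0$ does not embed into
$K_n$.
\end{itemize}
\end{Lem}

\begin{proof}
If $\phi:J\to(I')^n$ is a monomorphism, then the map
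\begin{equation}\label{onto}
E_n\longrightarrow\Hom(J,(I'')^n),\qquad d\mapsto d\phi
\end{equation}
is onto. So for fixed $J$ the pairs $(\phi,d)$ with $\phi$ injective and
$d\phi=0$ form a variety of dimension at most $\dim E_n+n\theta(J)$. For (a)
let $J$ run through the variety of modules of dimension vector $\delta$,
whose dimension does not depend on $n$. For (b) note that $\phi$ can be
rescaled, so that the nonempty fibres of the projection to $E_n$ have
positive dimension.
\end{proof}

\subsection{}\label{gamma}
Assume that for some dimension vector $\gamma$ there are infinitely many
$\theta$-stable modules, and choose $\gamma$ minimal with this property. Let
$\cN$ be the moduli space of semistable modules of dimension vector $\gamma$,
and let $e=\dim\cN$. Thus $\theta(\gamma)=0$ and $e\ge1$.

\begin{Lem}\label{stable}
For all large $n$ the following hold:
\begin{itemize}
\item[(a)] If $0\neq\delta\le\gamma$, $\theta(\delta)=0$ and
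$J\in\Gr_\delta(K_n)$, then $\delta=\gamma$ and $J$ is stable.
\item[(b)] If $J$ is semistable of dimension vector $\gamma$, then every
nonzero homomorphism $J\to K_n$ is injective.
\end{itemize}
\end{Lem}

\begin{proof}
By Lemma~\ref{count}(a), all submodules of $K_n$ with dimension vector at
most $\gamma$ satisfy $\theta\ge0$. So the module $J$ of (a) is semistable,
and it contains a stable submodule. There are only finitely many stable
modules with dimension vector less than $\gamma$, and by
Lemma~\ref{count}(b) none of them embeds into $K_n$. This proves (a). In (b)
the image satisfies $\theta\le0$ as a quotient of $J$, and $\theta\ge0$ as a
submodule of $K_n$. So (a) applies to it.
\end{proof}

It follows that $h_n(J)=\hom(J,K_n)$ vanishes on the semistable modules of
dimension vector $\gamma$ which are not stable, and defines a constructible
function on $\cN$. The fibre of the natural map $\Gr_\gamma(K_n)\to\cN$ over
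$J$ is the projective space of $\Hom(J,K_n)$. Hence
\begin{equation}\label{integral}
\chi_\gamma(n)=\int_\cN h_n .
\end{equation}

\subsection{}
The variety $\cN$ may be singular and need not carry a universal family. We
get around this as follows.

\begin{Lem}\label{cover}
There are finitely many smooth irreducible projective varieties $Y_j$, each
carrying a family of semistable modules of dimension vector $\gamma$, such
that the induced maps $\pi_j:Y_j\to\cN$ are generically finite onto their
images and
\[
\mathbf 1_\cN=\sum_j a_j\,(\pi_j)_*\mathbf 1_{Y_j}
\]
with $a_j\in\Q$. Moreover $a_j>0$ whenever $\dim Y_j=e$.
\end{Lem}

\begin{proof}
Let $P$ be a projective module which maps onto every module of dimension
vector $\gamma$. The modules of dimension vector $(\gamma,1)$ over the
one-point extension of $A$ by $P$ are the pairs consisting of a module $J$
and a map $P\to J$. Consider the weight
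\[
(\delta,a)\longmapsto(|\gamma|+1)\,\theta(\delta)+|\delta|-a|\gamma| .
\]
For this weight every semistable pair is stable, and its module $J$ is
$\theta$-semistable. Conversely the pair is stable if $J$ is
$\theta$-semistable and $P\to J$ is onto. By \ref{king} the stable pairs form
a projective variety with a universal family, and this variety maps onto
$\cN$.

Each irreducible closed subset of $\cN$ is the image of a closed subvariety
of the same dimension in this variety. Resolving its singularities we get a
map $\pi:Y\to\cN$ of the required kind, and $\pi_*\mathbf 1_Y$ is a positive
constant on a dense open subset of the image. The lemma follows by induction
on the dimension of the support.
\end{proof}

\begin{Prop}\label{growth}
There is a rational number $C>0$ such that
\[
\chi_\gamma(n)=(-1)^{e-1}C\,n^e+O(n^{e-1}).
\]
\end{Prop}

\begin{proof}
Let $\pi:Y\to\cN$ be one of the maps of Lemma~\ref{cover}. Let $\cE'_n$ and
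$\cE''_n$ be the vector bundles on $Y$ with fibres $\Hom(J,(I')^n)$ and
$\Hom(J,(I'')^n)$. They have the same rank, since $\theta(\gamma)=0$. By the
construction of $\cN$, the class
\[
\ell=c_1(\cE''_1)-c_1(\cE'_1)
\]
is the pull-back of an ample rational class on $\cN$.

Let $p:\PP\to Y$ be the bundle of lines in $\cE'_n$, and let
$\eta=c_1(\orb(1))$. The morphism $d$ defines a section of
$p^*\cE''_n\otimes\orb(1)$. Its zero set $Y_n$ has fibres
$\PP\Hom(J,K_n)$ over $Y$, so
\[
\chi(Y_n)=\int_Y h_n\circ\pi .
\]
By Lemma~\ref{stable}(b), $Y_n$ is contained in the open subset of $\PP$
consisting of monomorphisms. By (\ref{onto}) the sections coming from $E_n$
generate the bundle on this open subset. Since $d$ is generic, our section is
transversal to the zero section. Thus $Y_n$ is smooth and projective, and its
total Chern class is the restriction of
\[
c(TY)\ c\big((\cE'_n-\cE''_n)\otimes\orb(1)\big)
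=c(TY)\sum_{i\ge0}c_i(\cE'_n-\cE''_n)\,(1+\eta)^{-i}.
\]
We also have
\[
p_*\big(\eta^j\,c_{\rm top}(p^*\cE''_n\otimes\orb(1))\big)
=c_{j+1}(\cE''_n-\cE'_n).
\]
The Gauss--Bonnet formula therefore gives
\[
\chi(Y_n)=\sum_{i,j\ge0}\binom{-i}{j}\,
\deg\Big(c(TY)\,c_i(\cE'_n-\cE''_n)\,c_{j+1}(\cE''_n-\cE'_n)\Big).
\]
Now $c_i(\cE''_n-\cE'_n)$ is a polynomial in $n$ of degree at most $i$, with
$\ell^i/i!$ as coefficient of $n^i$. Hence $\chi(Y_n)$ is a polynomial in $n$
of degree at most $\dim Y$. If $\dim Y=e$, then its coefficient of $n^e$ is
\[
\deg(\ell^e)\sum_{i+j+1=e}\binom{-i}{j}\frac{(-1)^i}{i!\,(j+1)!}
=\frac{(-1)^{e-1}}{e!}\binom{2e-2}{e-1}\deg(\ell^e),
\]
by Vandermonde's identity. Here $\deg(\ell^e)>0$, because $\pi$ is
generically finite. We conclude by (\ref{integral}) and Lemma~\ref{cover}.
\end{proof}

In particular, for large $n$ the module $K_n$ has a nonzero submodule with
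$\theta=0$. By Lemma~\ref{kernel} the weight $n\theta$ is not rigid, and so
$\theta$ is not rigid. This proves the ``only if'' part of
Theorem~\ref{ThmC}.

\begin{example}
{\rm
Let $A$ be the path algebra of the quiver with $k\ge2$ arrows from a vertex
$1$ to a vertex $2$. Let $I'$ and $I''$ be the injective hulls of the simple
modules at $2$ and at $1$. Then $\gamma=(1,1)$ and $\cN=\PP^{k-1}$, and the
support of $h_n$ is the zero set of a generic $n\times n$ determinant of
linear forms. For $k=2$ we get $\chi_\gamma(n)=n$. For $k=3$ the Grassmannian
is a smooth plane curve of degree $n$, and $\chi_\gamma(n)=3n-n^2$.
}
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Semicanonical bases and vanishing cycles}\label{van}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{}
We return to the Dynkin quiver $Q$. We write a point of $\Lam_\V$ as
$X=(x,\xi)$, where $x\in\rep(Q,\V)$ and $\xi$ is a covector conormal to the
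orbit of $x$. Following \cite{Lu00} we identify $U(\n)$ with an algebra of
constructible functions on the varieties $\Lam_\V$. The monomial in the
Chevalley generators given by a word $\ii$ becomes the function $d_\ii$ whose
value at $X$ is the Euler characteristic of the variety of $X$-stable flags
of type $\ii$. Let $\varphi_X\in\C[N]$ be the evaluation at $X$. Then
$\rho_\mm=\varphi_X$ for $X$ generic in $Z_\mm$, and hence
$c_{\mm,\mm'}=b_{\mm'}(X)$.

Restriction to $\rep(Q,\V)$ identifies the part of $U(\n)$ of degree $|\V|$
with the space of functions which are constant on orbits
\cite[10.19, 12.12]{Lu91}. For an equivariant complex $P$ on $\rep(Q,\V)$ let
$[P]\in U(\n)$ be the element which restricts to the Euler characteristic of
the stalks of $P$. With $L_\mm$ normalized to be perverse, we have
$b_\mm=(-1)^{\dim\orb_\mm}[L_\mm]$.

\subsection{}\label{morse}
For a holomorphic function $h$ defined near $x$ we denote by $\Phi_h$ the
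vanishing cycle functor at the value $h(x)$. Thus $\Phi_h(P)_x$ is the
cohomology, with coefficients in $P$, of a small ball around $x$ relative to
the Milnor fibre. We shall use the following standard fact \cite{KSch}.
Suppose that $P$ is perverse, that $SS(P)$ is contained near $(x,dh(x))$ in
the conormal bundle of a submanifold $\orb$, and that $x$ is a nondegenerate
critical point of $h|_\orb$. Then, near $x$, the complex $\Phi_h(P)$ is
supported at $x$ and concentrated in degree $0$. Its dimension is the
multiplicity of the conormal bundle of $\orb$ in $CC(P)$.

The next lemma is an application of A'Campo's theorem \cite{AC}, which states
that at a critical point of a function on a smooth variety the monodromy of
the Milnor fibre has Lefschetz number $0$.

\begin{Lem}\label{trace}
Let $X=(x,\xi)\in\Lam_\V$ and $dh(x)=\xi$. Then $[P](X)$ is the alternating
trace of the monodromy on $\Phi_h(P)_x$.
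\end{Lem}

\begin{proof}
Both sides are additive in $P$. There are finitely many orbits and the
stabilizers are connected, so both sides depend only on $[P]$, and linearly.
We may thus assume that $P=R\pi_*\C$, where $\pi$ is the projection to
$\rep(Q,\V)$ from the smooth variety of pairs $(y,\mathfrak f)$ with
$\mathfrak f$ a $y$-stable flag of type $\ii$. In this case $[P]=d_\ii$.

As $\pi$ is proper, the trace is the integral over $\pi^{-1}(x)$ of the local
traces on $\Phi_{h\pi}(\C)$. The local trace is $0$ at a regular point of
$h\pi$, and it is $1$ at a critical point by A'Campo's theorem. The image of
the differential of $\pi$ at $(x,\mathfrak f)$ is spanned by the tangent
space to the orbit of $x$ and by the representations which stabilize
$\mathfrak f$. The covector $\xi$ kills the first space. It kills the second
one if and only if $\mathfrak f$ is $\xi$-stable. So the critical points in
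$\pi^{-1}(x)$ are the $X$-stable flags.
\end{proof}

\begin{Cor}\label{ineq}
We have $|c_{\mm,\mm'}|\le\mu_{\mm,\mm'}$ and $c_{\mm,\mm}=1$. In particular
$c_{\mm,\mm'}=0$ unless $\orb_\mm\subseteq\overline{\orb_{\mm'}}$.
\end{Cor}

\begin{proof}
Take $X$ generic in $Z_\mm$, and $h$ as in \ref{morse}. Then
$\pm c_{\mm,\mm'}$ is the trace of the monodromy on a space of dimension
$\mu_{\mm,\mm'}$, and the eigenvalues of the monodromy are roots of unity.
For $\mm'=\mm$ apply A'Campo's theorem to $h|_{\orb_\mm}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cluster expansions}\label{clus}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{}
A $\Lam$-module $X$ is {\it rigid} if $\Ext^1_\Lam(X,X)=0$. This holds if and
only if its orbit is open in $\Lam_\V$ \cite{GLS2}. The algebra $\C[N]$ is a
cluster algebra, and each of its seeds is given by a maximal rigid module
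$T=T_1\oplus\cdots\oplus T_r$. We call these modules {\it reachable}. If $T$
is reachable, then so are $\Omega^{\pm1}T\oplus\Lam$, where $\Omega$ is the
syzygy functor \cite{GLS4,GLS5}.

Fix a reachable $T$, and let $T_1,\ldots,T_s$ be its non-projective summands.
Set $z_i=\varphi_{T_i}$, and let $B$ be the exchange matrix, an $r\times s$
matrix of rank $s$. For $g\in\Z^r$ and $\gamma\in\Z^s$ we write
$\bil{g,\gamma}=\sum_{i\le s}g_i\gamma_i$. Put
\[
A=\underline{\End}_\Lam(T)^{\rm op},\qquad
F=\Ext^1_\Lam(T,-):\md\Lam\longrightarrow\md A .
\]
Every $\Lam$-module $X$ fits into an exact sequence
\begin{equation}\label{resol}
0\longrightarrow T'\stackrel{f}{\longrightarrow}T''\longrightarrow X
\longrightarrow0
\end{equation}
with $T',T''\in\add(T)$. The {\it index} $g(X)=[T'']-[T']\in\Z^r$ does not
depend on the sequence. By \cite{GLS5} we have, with the appropriate sign
convention for $B$,
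\begin{equation}\label{CC}
\varphi_X=\sum_{\gamma\in\N^s}\chi(\Gr_\gamma(FX))\ z^{\,g(X)+B\gamma}.
\end{equation}

The stable category of $\Lam$ is $2$-Calabi--Yau. Hence $\Ext^2_\Lam(T,-)$ is
an equivalence from the image of $\add(T)$ in the stable category to the
category of injective $A$-modules. Let $d=\Ext^2_\Lam(T,f)$. By the long
exact sequence of (\ref{resol}), the kernel of $d$ is $FX$. The weight of $d$
is $-\bil{g(X),-}$.

\begin{Lem}\label{ext}
The module $X$ is rigid if and only if $d$ is rigid.
\end{Lem}

\begin{proof}
Consider the exact sequence
\[
\sHom(T'',X)\to\sHom(T',X)\to\Ext^1(X,X)\to\Ext^1(T'',X)\to\Ext^1(T',X).
\]
Every map from $T'$ or $T''$ to $X$ lifts to $T''$, so the cokernel of the
first map is $\mathsf E(d)$. The last map is dual to
$\Ext^1(X,T')\to\Ext^1(X,T'')$. For $U\in\add(T)$ the space $\Ext^1(X,U)$ is
the cokernel of $\sHom(f,U)$. So this dual map also has cokernel
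$\mathsf E(d)$, and $\dim\Ext^1(X,X)=2\dim\mathsf E(d)$.
\end{proof}

\subsection{}\label{quantum}
The seed $T$ has a quantization \cite{GLS6}. This is a quantum torus over
$\Z[v^{\pm1}]$, with basis $\zz^a$ $(a\in\Z^r)$ and product
\[
\zz^a\,\zz^b=v^{\lambda(a,b)}\,\zz^{a+b},
\]
where $\lambda$ is a skew-symmetric form satisfying
\begin{equation}\label{compat}
\lambda(a,B\gamma)=\kappa\,\bil{a,\gamma}
\end{equation}
for some integer $\kappa\neq0$. Replacing $v$ by $v^{-1}$ if necessary, we
assume that $\kappa>0$. The quantum torus contains the quantum coordinate
ring of $N$. After rescaling by powers of $v$ and localizing at the frozen
variables, the quantum dual canonical basis becomes a family
$(\beta_g)_{g\in\Z^r}$ with the following properties.

\begin{itemize}
\item[(B1)] We have
$\beta_g=\sum_{\gamma\in\N^s}p_{g,\gamma}(v)\,\zz^{g+B\gamma}$, a finite sum,
with $p_{g,0}=1$.
\item[(B2)] We have $p_{g,\gamma}(v)=p_{g,\gamma}(v^{-1})\in\N[v^{\pm1}]$.
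\item[(B3)] The structure constants of $(\beta_g)$ belong to $\N[v^{\pm1}]$.
\item[(B4)] The quantum cluster monomials are among the $\beta_g$.
\end{itemize}
Property (B3) is due to Lusztig \cite{Lu91}, and (B4) is proved in
\cite{KKKO,Q1}. For (B1) and (B2) see \cite{KK,Q1,Q2}; by \cite{KK} they hold
for either sign convention for $B$.

Let $\beta_g(1)$ be the specialization at $v=1$. Those $\beta_g(1)$ which lie
in $\C[N]$ are the elements of $\B^*$. Expand $\varphi_X$ in this basis, and
consider the indices $g$ occurring which are minimal for the partial order
given by $g\le g+B\gamma$ $(\gamma\in\N^s)$. Comparing (B1) with (\ref{CC})
we find that
\begin{equation}\label{expand}
\varphi_X\in\beta_{g(X)}(1)+\sum_{\gamma\neq0}\Z\,\beta_{g(X)+B\gamma}(1).
\end{equation}

\subsection{}\label{standard}
We now take for $T$ the direct sum of the modules $\Lam\otimes_{\C Q}M_i$. It
gives the initial seed attached to a reduced word adapted to an orientation
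of the Dynkin diagram \cite{GLS3,GLS4}. We call it the {\it standard seed}.
Recall that $\Lam$ is the tensor algebra of a $\C Q$-bimodule $\Theta$ with
$\Theta\otimes_{\C Q}-\cong\tau^{-1}$, see \cite{Rin}. So for every
$\Lam$-module $X$ whose restriction to $\C Q$ is $M(\mm)$, the usual
presentation of a module over a tensor algebra reads
\begin{equation}\label{stdres}
0\longrightarrow\Lam\otimes_{\C Q}\tau^{-1}M(\mm)\longrightarrow
\Lam\otimes_{\C Q}M(\mm)\longrightarrow X\longrightarrow0 .
\end{equation}
Thus $g(X)=G\mm$, where $G$ is the linear map
$[M_i]\mapsto[M_i]-[\tau^{-1}M_i]$. It is unitriangular, hence an
automorphism of $\Z^r$.

Let $T'$ and $T''$ be the first two terms of (\ref{stdres}), and let $I'$ and
$I''$ be their images under $\Ext^2_\Lam(T,-)$. The pair $(I',I'')$ has
weight $\theta=-\bil{G\mm,-}$. We use the notation of Section~\ref{grass} for
this pair. Part (a) of the next lemma is a special case of \cite{GLS5,Pl}.

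\begin{Lem}\label{dict}
\begin{itemize}
\item[(a)] We have
$\rho_{n\mm}=\sum_\delta\chi_\delta(n)\,z^{\,nG\mm+B\delta}$.
\item[(b)] If $\theta$ is rigid, then $Z_\mm$ contains an open orbit.
\item[(c)] We have $b^*_\mm=\beta_{G\mm}(1)$.
\end{itemize}
\end{Lem}

\begin{proof}
The cokernel of any monomorphism $f:T'\to T''$ has index $G\mm$. Since $G$ is
injective, its restriction to $\C Q$ is $M(\mm)$. Conversely every module
with this restriction is such a cokernel. Hence the cokernel of a generic $f$
is a generic point of $Z_\mm$, and the corresponding morphism $d:I'\to I''$
is generic too. Passing from $\mm$ to $n\mm$ replaces $T'$ and $T''$ by their
$n$-th powers. So (a) follows from (\ref{CC}), and (b) follows from
\ref{rigid} and Lemma~\ref{ext}.

By (\ref{expand}) we have $\beta_{G\mm}(1)=b^*_{\sigma(\mm)}$ for some
$\sigma(\mm)$ with $c_{\mm,\sigma(\mm)}=1$. The map $\sigma$ is injective, so
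it permutes the finitely many orbits of each $\rep(Q,\V)$. By
Corollary~\ref{ineq} we have
$\orb_\mm\subseteq\overline{\orb_{\sigma(\mm)}}$ for all $\mm$. Therefore
$\sigma$ is the identity.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A bound for the dual canonical basis}\label{bound}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The following estimate should be contrasted with Proposition~\ref{growth}.

\begin{Prop}\label{bounded}
Fix $g,h\in\Z^r$ and $\gamma\in\N^s$, and set $\theta=-\bil{g,-}$.
\begin{itemize}
\item[(a)] If $\theta(\gamma)<0$, then $p_{ng+h,\gamma}=0$ for all large $n$.
\item[(b)] If $\theta(\gamma)=0$, then $p_{ng+h,\gamma}(1)$ is bounded
independently of $n\ge1$.
\end{itemize}
\end{Prop}

\begin{proof}
Let $U=\bigoplus_{i\le s}T_i^{\max(0,-g_i)}$, let $w$ be the index of
$\Omega^{-1}U$, and set $u=g-w$. The injective hull of $U$ gives a sequence
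(\ref{resol}) for $\Omega^{-1}U$. Hence $w_i=\min(0,g_i)$ and $u_i\ge0$ for
$i\le s$. By (B4) we have $\beta_u=\zz^u$ and
$\beta_w(1)=\varphi_{\Omega^{-1}U}$. Put
\[
\nu(\delta)=-\bil{w,\delta}\ge0,\qquad(\delta\in\N^s).
\]
The module $F\Omega^{-1}U$ is injective, and the $i$-th simple module occurs
$-w_i$ times in its socle. Every nonzero submodule meets the socle. So
(\ref{CC}) and (B2) show that
\begin{equation}\label{socle}
\delta\neq0,\quad p_{w,\delta}\neq0\quad\Longrightarrow\quad\nu(\delta)\ge1.
\end{equation}

Let $\Pi_n$ be the product $\beta_u^n\,\beta_h\,\beta_w^n$, multiplied by the
power of $v$ which makes the coefficient of $\zz^{ng+h}$ equal to $1$. By
(B1)--(B3) it is the sum of $\beta_{ng+h}$ and of other basis vectors with
coefficients in $\N[v^{\pm1}]$. Hence $p_{ng+h,\gamma}$ is bounded, degree by
degree, by the coefficient of $\zz^{ng+h+B\gamma}$ in $\Pi_n$. The terms which
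contribute to this coefficient are the products
\[
\zz^{nu}\cdot p_{h,\gamma_0}\zz^{h+B\gamma_0}\cdot
p_{w,\gamma_n}\zz^{w+B\gamma_n}\cdots\,p_{w,\gamma_1}\zz^{w+B\gamma_1},
\qquad \gamma_0+\cdots+\gamma_n=\gamma .
\]
For $k\ge1$ the factor containing $\gamma_k$ has $n-k$ factors involving $w$
on its left and $k-1$ on its right. Moreover at most $|\gamma|$ of the
$\gamma_k$ are nonzero. Using (\ref{compat}) we find that all exponents of
$v$ contributed by such a product to $\Pi_n$ are of the form
\[
\kappa\Big(-n\,\theta(\gamma)+2n\,\nu(\gamma_0)
+\sum_{k=1}^n(2k-1)\,\nu(\gamma_k)\Big)+O(1),
\]
where the error term is bounded in terms of $g$, $h$ and $\gamma$ only.

If $\theta(\gamma)<0$, then all these exponents are positive for large $n$.
Since $p_{ng+h,\gamma}$ is invariant under $v\mapsto v^{-1}$, it must vanish.

Suppose that $\theta(\gamma)=0$. By (\ref{socle}) there is an integer $k_0$,
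independent of $n$, such that a nonpositive exponent can only occur if
$\gamma_k=0$ for all $k>k_0$. This leaves a bounded number of products, with
bounded coefficients. Hence the sum of the coefficients of $p_{ng+h,\gamma}$
in nonpositive degrees is bounded. By symmetry $p_{ng+h,\gamma}(1)$ is at
most twice this sum.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{ThmB}}\label{proofB}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We work in the standard seed. Set $g=G\mm$ and $\theta=-\bil{g,-}$. Since
$Z_\mm$ has no open orbit, $\theta$ is not rigid, by Lemma~\ref{dict}(b). By
Theorem~\ref{ThmC} we can choose $\gamma$ as in \ref{gamma}. According to
(\ref{expand}) we may write
\[
\rho_{n\mm}=\sum_{\delta\in\N^s}c_\delta(n)\,\beta_{ng+B\delta}(1).
\]
Comparing with Lemma~\ref{dict}(a) we get, for every $\delta$,
\begin{equation}\label{recursion}
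\chi_\delta(n)=c_\delta(n)+
\sum_{\delta'<\delta}c_{\delta'}(n)\ p_{ng+B\delta',\,\delta-\delta'}(1).
\end{equation}
We only consider the finitely many $\delta\le\gamma$, and we take $n$ large.

We first show by induction that $c_\delta(n)=0$ if $\theta(\delta)<0$. The
left-hand side of (\ref{recursion}) vanishes by Lemma~\ref{count}(a). The
terms with $\theta(\delta')<0$ vanish by induction. For the other terms we
have $\theta(\delta-\delta')<0$, and they vanish by
Proposition~\ref{bounded}(a).

Now let $\theta(\delta)=0$. For the same two reasons only the terms with
$\theta(\delta')=0$ remain in (\ref{recursion}). By
Proposition~\ref{bounded}(b) their second factors are bounded. If
$\delta<\gamma$, then $\chi_\delta(n)$ is $1$ for $\delta=0$ and is $0$
otherwise, by Lemma~\ref{stable}(a). By induction $c_\delta(n)$ is bounded
for all these $\delta$. Taking $\delta=\gamma$ and using
Proposition~\ref{growth} we obtain
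\[
c_\gamma(n)=\chi_\gamma(n)+O(1)=(-1)^{e-1}C\,n^e+O(n^{e-1}).
\]

In particular $\beta_{ng+B\gamma}(1)$ occurs in the expansion of
$\rho_{n\mm}\in\C[N]$, so it belongs to $\B^*$. Set $\uu=G^{-1}B\gamma$,
which is nonzero. By Lemma~\ref{dict}(c) we have $n\mm+\uu\in\N^r$ and
$c_\gamma(n)=c_{n\mm,\,n\mm+\uu}$. The inequality for
$\mu_{n\mm,\,n\mm+\uu}$ is Corollary~\ref{ineq}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{End of the proof of Theorem~\ref{ThmA}}\label{proofA}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{}
Corollary~\ref{ineq} shows that (d) implies (b) and that (e) implies (c).
Clearly (d) implies (e), and (b) implies (c). By Theorem~\ref{ThmB}, (c)
implies (a). It remains to prove that (a) implies (d). Direct powers of a
rigid module are rigid, so it is enough to treat $n=1$.

Let $X=(x,\xi)\in Z_\mm\subseteq\Lam_\V$ be rigid, and let $\Sigma$ be the
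set of all $\mm'$ with $Z_\mm\subseteq SS(L_{\mm'})$. We have to show that
$\Sigma$ has only one element.

\begin{Lem}\label{commute}
The vectors of the quantum dual canonical basis labelled by $\Sigma$ commute
with each other.
\end{Lem}

\begin{proof}
Let $\C^*$ act on $\rep(Q,\V\oplus\V)$ by scaling the second copy of $\V$. We
write the points of this space as block matrices $y=(y_{ij})$, so that the
fixed points are the diagonal ones. Let $\Res$ be the hyperbolic restriction
to the fixed points \cite{Br}. Up to a shift this is Lusztig's restriction
functor. For a simple equivariant perverse sheaf $L$, the complex $\Res L$ is
a direct sum of complexes $(L_{\mm_1}\boxtimes L_{\mm_2})[k]$. The graded
multiplicities are the structure constants of the quantum dual canonical
basis, up to a power of $q$ which depends only on $|\V|$ \cite{Lu91}.

Choose a polynomial $h$ with $dh(x)=\xi$ such that $x$ is a nondegenerate
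critical point of $h|_{\orb_\mm}$. For a bilinear form $\psi$ consider the
$\C^*$-invariant function
\[
\widetilde h(y)=h(y_{11})+h(y_{22})+\psi(y_{12},y_{21}).
\]
Its differential at $x\oplus x$ is $\xi\oplus\xi$. The tangent space of
$\orb_{2\mm}$ at $x\oplus x$ consists of four copies of $T_x\orb_\mm$, of
weights $0,0,1,-1$. The Hessian of $\widetilde h|_{\orb_{2\mm}}$ is
nondegenerate on the part of weight $0$, and for generic $\psi$ it pairs the
two other parts perfectly. Since $X\oplus X$ is rigid, $\Lam_{\V\oplus\V}$
coincides near $X\oplus X$ with the conormal bundle of $\orb_{2\mm}$. By
\ref{morse} the complex $\Phi_{\widetilde h}(L)$ is, near $x\oplus x$,
supported at this point and concentrated in degree $0$.

Hyperbolic restriction commutes with the vanishing cycles of an invariant
function \cite{Ric}. Therefore
\[
\Phi_{h\oplus h}(\Res L)_{(x,x)}\cong
\big(\Res\,\Phi_{\widetilde h}(L)\big)_{(x,x)}\cong
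\Phi_{\widetilde h}(L)_{x\oplus x}
\]
is concentrated in degree $0$. On the other hand, by \ref{morse} again, a
summand $(L_{\mm_1}\boxtimes L_{\mm_2})[k]$ of $\Res L$ contributes a space
of dimension $\mu_{\mm,\mm_1}\mu_{\mm,\mm_2}$ in degree $-k$. So $k=0$ if
$\mm_1,\mm_2\in\Sigma$. Thus the products of the two corresponding basis
vectors, taken in either order, are integral combinations of basis vectors
multiplied by one and the same power of $q$. They agree at $q=1$, so they are
equal.
\end{proof}

\subsection{}
We now use the Chamber Ansatz in the form given in \cite{GLS5}. Let
$(i_1,\ldots,i_r)$ be a reduced word for the longest element of the Weyl
group, and let
\[
(t_1,\ldots,t_r)\longmapsto\exp(t_1e_{i_1})\cdots\exp(t_re_{i_r})
\]
be the corresponding chart of $N$. There is a reachable module $T$ with the
following two properties. First, the Laurent monomials in the $z_i$ are the
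same as the Laurent monomials in the $t_k$. Second, if a $\Lam$-module $X$
has a partial flag of the type prescribed by
$e_{i_1}^{(a_1)}\cdots e_{i_r}^{(a_r)}$, then
$t^a=z^{g(X)+B\gamma}$ for some $\gamma\in\N^s$, and the variety of these
flags is isomorphic to $\Gr_\gamma(FX)$. We work in this seed, and we set
$g=g(X)$ for our rigid module $X$.

Let $\mm'\in\Sigma$, and write $b^*_{\mm'}=\beta_{g'}(1)$ and $z^{g'}=t^a$.
The monomial $t^a$ occurs in $b^*_{\mm'}$, which means that $b_{\mm'}$ occurs
in $e_{i_1}^{(a_1)}\cdots e_{i_r}^{(a_r)}$. So $L_{\mm'}$ is a shifted
summand of the direct image sheaf attached to this monomial. By
\cite[\S13]{Lu91} every point of $SS(L_{\mm'})$, in particular $X$, has a
flag of this type. Hence $g'=g+B\gamma$ with $\Gr_\gamma(FX)\neq\emptyset$.

By (\ref{expand}) the vector $\beta_g(1)$ occurs in $\rho_\mm=\varphi_X$, so
by Corollary~\ref{ineq} it is labelled by an element of $\Sigma$. By
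Lemma~\ref{commute}, $\beta_g$ and $\beta_{g'}$ commute. Comparing the
coefficients of $\zz^{g+g'}$ in their two products we get
\[
0=\lambda(g,g')=\kappa\,\bil{g,\gamma}.
\]
But $FX$ is the kernel of a rigid morphism of weight $-\bil{g,-}$, by
Lemma~\ref{ext}. So Lemma~\ref{kernel} forces $\gamma=0$. Thus $g'=g$ for
every $\mm'\in\Sigma$, and $\Sigma$ has only one element. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concluding remarks}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{}
By Theorem~\ref{ThmA} the bases $\B$ and $\cS$ coincide if and only if all
the $SS(L_\mm)$ are irreducible, and this happens if and only if every
component has an open orbit. The last condition is clear when $\Lam$ is
representation-finite, and it fails as soon as $Q$ contains $\A_5$ or $\D_4$
\cite{GLS1}. We recover \cite[Theorem 1.2]{GLS1}, without a separate
calculation in type $\A_4$.

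\subsection{}
Theorem~\ref{ThmB} is a statement about large multiples. The example in type
$\A_5$ shows that a restriction of this kind is necessary. Our proof gives no
useful bound for the first $n$ with $\rho_{n\mm}\neq b^*_{n\mm}$, because
Theorem~\ref{ThmC} does not control the size of $\gamma$. In particular we do
not describe the individual components without an open orbit on which the two
bases happen to agree.

\end{document}
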